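# Networks in Spacetime: Every Quantum Channel without Superluminal Influence Is Approximately Realisable

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that all no-influence constraints of a finite-dimensional unitary can be displayed at once, up to arbitrarily small error, by a network of quantum channels. The network uses a shared entangled state and one round of communication, and it has a path from an input to an output only where the constraints allow one. The same holds for every channel with a finite-dimensional unitary dilation that satisfies the constraints. This proves van der Lugt's conjecture on relativistic realisability in approximate form. The exact form is known to fail with finite-dimensional resources.

The main tool is a sharing theorem: unitary groups that commute according to a graph can be made to act locally on shares placed along its edges. The proof refines a cyclic pattern of dependencies into a nilpotent one.

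For a fixed number of inputs and outputs, dimension $d$ and error $\varepsilon$ cost $O(d^2\log(d/\varepsilon))$ qubits. For Clifford unitaries and classical reversible maps there is no error.

## 1 Introduction

The statement that one part of a system 'cannot affect' another has two meanings. It may describe a process from the outside: varying a certain input never changes a certain output. It may also describe how the process is built: in the diagram of its components, no path leads from that input to that output. Relativity imposes the second meaning, since every component must sit somewhere and every wire must point to the future. What one can test is the first, and it is far from clear how to get from the first to the second.

The difficulty is visible with three qubits. Let $U=\mathrm{CZ}_{12}\mathrm{CZ}_{23}$. The two gates commute, so input 1 cannot affect output 3 and input 3 cannot affect output 1. Yet applying $\mathrm{CZ}_{12}$ first creates a path from input 1 to output 3, and applying it last creates a path from input 3 to output 1. Here there is a remedy: copy qubit 2 in the computational basis, give one copy to each gate, and undo the copying afterwards. But this depends on the gates being diagonal, and a general unitary with many interlocking constraints offers nothing of the kind.

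For non-unitary channels the passage can be impossible. Beckman, Gottesman, Nielsen and Preskill [2] found channels that do not signal faster than light, but which no relativistic process implements. Van der Lugt [13] argued that such examples are fine-tuned, and conjectured that all other channels without superluminal signalling can be realised in spacetime. In the terminology of [14], the question is whether *absence of superluminal influence* is equivalent to *realisability*. It is the version, for circuits of channels, of the open problem of causal decompositions.

### 1.1 Structure of this text

There are two themes. The first, in Sections 2 and 5, is the relation between networks and influence. The second, in Sections 3 and 4, is the sharing theorem.

The language of networks is taken from Hellström's theory of network rewriting [9]. He attaches to a network its *transference*, the Boolean matrix that records its paths, and uses it to control the replacement of one piece by another. His central observation is that parts may feed into each other in both directions, provided that the Boolean matrix of their detailed dependencies is nilpotent. Here the transference is the quantity to be lowered by rewriting. A similar nilpotence condition allows neighbouring parties to read each other's imprecise variables without the imprecision feeding back on itself. The question of when absence of influence can be witnessed by absence of paths is not considered in [9], and the Diamond Lemmas of that paper will not be needed.

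Earlier work on this question restricts the pattern of constraints. A single constraint can always be displayed [6, 15]. Arrighi, Nesme and Werner [1] treat arbitrary patterns, but their circuits may have more paths than the pattern allows. Lorenz and Barrett [12] give exact decompositions, into circuits with direct sums, when there are at most three inputs or at most three outputs, and in some cases with four of each. One-dimensional cellular automata are treated in [16], and van der Lugt and Lorenz [14] characterise the patterns for which ordinary unitary circuits suffice. In another direction, non-local quantum computation [3, 4] and Dolev's extension of it [5] compress a *given* network into one round. The present result allows every pattern and needs no network to start from.

Several ingredients are borrowed. Encoding a vector relative to a group-valued register is the standard use of a quantum reference frame [11]. The variables of Section 3 are modelled on the retractions of a graph product of groups onto its standard subgroups. The sharing theorem can be seen as a unitary analogue of Zielonka's theorem on asynchronous automata [17]. Hiding small errors in larger noise is a familiar device in cryptography, and the truncation uses a kernel of de la Vallée Poussin type. As far as I know, Theorems 4.5 and 5.1 are new.

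### 1.2 Preview of results

Let a channel $\mathcal E$ have $m$ inputs and $n$ outputs, and let $q$ be a Boolean $n\times m$ matrix. Suppose $\mathcal E$ has a $d$-dimensional unitary dilation in which input $j$ does not influence output $i$ whenever $q_{ij}=0$. Theorem 5.1 provides a network with transference $q$ that is within $\varepsilon$ of $\mathcal E$ and whose internal edges carry at most
$$c^{\,m+n}\,d^2\log(d/\varepsilon)$$
qubits, for an absolute constant $c$. Corollary 5.3 is the resulting statement about spacetimes.

I know the conjecture from the abstract of [13] and the summary in [14], where influence is a notion for unitaries. A general channel is therefore taken here to be free of superluminal influence when some finite-dimensional unitary dilation of it is. For unitary channels no such choice of definition is involved.

### 1.3 Notation

The set $\{1,\dots,N\}$ is written $[N]$. Boolean matrices are ordered entry by entry, with rows for outputs and columns for inputs. Hilbert spaces are finite-dimensional, apart from the $L^2$ spaces of Section 4. A *channel* is a completely positive trace-preserving map. The operator norm is $\|\cdot\|$ and the diamond norm is $\|\cdot\|_\diamond$. Compact groups carry their Haar probability measure, and densities are taken with respect to it. The letter $c$ denotes an absolute constant, not always the same one.

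For unitaries we repeatedly use $\|ab-a'b'\|\le\|a-a'\|+\|b-b'\|$.

## 2 Networks and influence

Fix spaces $A_1,\dots,A_m$ and $B_1,\dots,B_n$, and put $A=\bigotimes_j A_j$ and $B=\bigotimes_i B_i$.

**Definition 2.1.** A **network** $G$ is a finite directed acyclic graph with $m$ input legs (edges without a tail) and $n$ output legs (edges without a head). Every edge carries a Hilbert space, and the legs carry the $A_j$ and $B_i$. Every vertex carries a channel from the tensor product of its incoming spaces to that of its outgoing spaces. Composing these gives a channel $\operatorname{eval}(G)$ from $A$ to $B$.

The **transference** $\operatorname{Trf}(G)$ is the Boolean matrix with a $1$ in position $(i,j)$ if and only if there is a directed path from input leg $j$ to output leg $i$.

These are the networks of [9, §§5–6], except that different edges may carry different spaces. A vertex without incoming edges prepares a state.

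**Definition 2.2.** A **one-round network of type $q$** has as vertices a *source*, an *encoder* for each input and a *decoder* for each output. Input leg $j$ enters encoder $j$, and output leg $i$ leaves decoder $i$. The internal edges go from the source to every other vertex, and from encoder $j$ to decoder $i$ whenever $q_{ij}=1$. The **size** of the network is the sum of $\log_2\dim$ over its internal edges.

The transference of such a network is $q$.

**Definition 2.3.** A **dilation** of a channel $\mathcal E$ from $A$ to $B$ consists of spaces $A_0$ and $B_0$, a unit vector $\alpha\in A_0$, and a unitary $U\colon A_0\otimes A\to B_0\otimes B$ such that
$$\mathcal E(\rho)=\operatorname{Tr}_{B_0}\bigl(U(|\alpha\rangle\langle\alpha|\otimes\rho)U^\dagger\bigr).$$
Its **dimension** is that of $A_0\otimes A$. Input $j$ **does not influence** output $i$ if the algebras $\operatorname{End}(A_j)$ and $U^\dagger\operatorname{End}(B_i)U$ commute. The dilation has **type $q$** if this holds for all $i\in[n]$ and $j\in[m]$ with $q_{ij}=0$.

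Nothing is required of $A_0$ and $B_0$. Recall that $\mathcal E$ *does not signal* from $j$ to $i$ if the adjoint $\mathcal E^\dagger$ maps $\operatorname{End}(B_i)$ into the commutant of $\operatorname{End}(A_j)$. Absence of influence in a dilation implies absence of signalling. For a unitary channel, regarded as its own dilation, the two are the same.

The easy direction is well known.

**Lemma 2.4.** *If $\operatorname{Trf}(G)\le q$, then $\operatorname{eval}(G)$ has a dilation of type $q$.*

*Proof.* By Stinespring's theorem, each vertex can be made unitary by giving it an extra input leg in a pure state and an extra output leg that is discarded. Collect the extra legs into $A_0$ and $B_0$, and let $U$ be the composite unitary. No new paths arise between the original legs.

Let $q_{ij}=0$. Cut the network so that the vertices reachable from input $j$ come after the cut and all others come before it. This gives $U=U_2U_1$, where $U_1$ does not touch input $j$ and $U_2$ does not touch output $i$. For $b\in\operatorname{End}(B_i)$ it follows that $U^\dagger bU=U_1^\dagger bU_1$, which commutes with $\operatorname{End}(A_j)$. ∎

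## 3 Distributed variables

**Definition 3.1.** A **commutation system** consists of a Hilbert space $S$ of dimension $d\ge2$, a graph on $[N]$ whose vertices are called *parties*, and a closed group $K_v$ of unitaries on $S$ for each party $v$. Write $v\sim w$ if $v$ and $w$ are equal or adjacent. It is required that $K_v$ and $K_w$ commute elementwise whenever $v\not\sim w$.

A **share** is a set $\{v,w\}$ with $v\sim w$, and a party **holds** the shares that contain it. For $T\subseteq[N]$, let $K_T$ be the closed group generated by the $K_v$ with $v\in T$. In particular $K_\varnothing=\{1\}$. Put $K=K_{[N]}$.

Such a system is fixed throughout this section and the next. The first aim is to store an element of $K$ so that each party can multiply it from the left while consulting only its neighbours. This is done by storing one element for every *set* of parties.

**Construction 3.2.** *Let $\mathbf K=\prod_{T\subseteq[N]}K_T$. For $g\in\mathbf K$ and $v\in T$, define the variable*
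$$h_{v,T}(g)=g_{T\setminus\{v\}}^{-1}\,g_T .$$
*For $\gamma\in K_v$, let $\gamma\cdot g$ be obtained from $g$ by replacing $g_T$ with $\gamma g_T$ for all $T\ni v$. (The party $v$ is regarded as part of the data of $\gamma$.)*

*Given $v\in T$, let $w_1<\dots<w_r$ be the parties in $T\setminus\{v\}$ adjacent to $v$, and put*
$$T_0=\{w\in T: w\not\sim v\},\qquad T_l=T_0\cup\{w_1,\dots,w_l\},$$
$$k^0_{v,T}(g)=h_{w_1,T_1}(g)\cdots h_{w_r,T_r}(g).$$
*Then the following hold for every $\gamma\in K_v$.*

1. *The map $g\mapsto\gamma\cdot g$ preserves the Haar measure of $\mathbf K$.*
2. *If $w\ne v$, then $h_{w,T}(\gamma\cdot g)=h_{w,T}(g)$.*
3. *$h_{v,T}(\gamma\cdot g)=k^0_{v,T}(g)^{-1}\,\gamma\,k^0_{v,T}(g)\,h_{v,T}(g)$.*
4. *$h_{1,[1]}(g)\,h_{2,[2]}(g)\cdots h_{N,[N]}(g)=g_{[N]}$.*

*Proof.* The map in claim 1 is a left translation of $\mathbf K$. For claim 2, the party $v$ lies in both or neither of $T$ and $T\setminus\{w\}$, so any factors $\gamma$ cancel. The product in claim 4 telescopes.

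The product $k^0=k^0_{v,T}(g)$ also telescopes. Since $T_r=T\setminus\{v\}$, this gives $g_{T\setminus\{v\}}=g_{T_0}k^0$. The element $g_{T_0}$ lies in $K_{T_0}$ and hence commutes with $\gamma$. Therefore
$$h_{v,T}(\gamma\cdot g)=\bigl(g_{T\setminus\{v\}}^{-1}\,\gamma\,g_{T\setminus\{v\}}\bigr)h_{v,T}(g)=(k^0)^{-1}\gamma\,k^0\,h_{v,T}(g).\qquad∎$$

**Example 3.3.** For two adjacent parties, party 1 has the variables $g_1$ and $g_2^{-1}g_{12}$, and party 2 has $g_2$ and $g_1^{-1}g_{12}$. Party 1 updates its first variable without reading anything, and updates its second by reading $g_2$. Party 2 does the same with the roles exchanged. Each party reads the other, but no variable depends on itself.

This holds in general. Let $R$ be the Boolean matrix, indexed by pairs $(v,T)$, that records which variables occur as factors of $k^0_{v,T}$. Every such factor has $|T_l|<|T|$, so $R^N=0$. Thus the dependencies between parties are cyclic, whereas those between variables are nilpotent, just as for Hellström's symmetric join [9, §7].

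This is the property needed below. Every variable will be stored with some noise, which must be much larger than the noise in the variables it reads. Positive noise levels with that property exist precisely when $R$ is nilpotent.

## 4 Sharing

A variable must be present in every share where it is read. When $K$ is infinite, exact copies of a Haar-distributed variable do not define a vector in a tensor product of $L^2$ spaces. Noisy copies do.

### 4.1 Noise

Two elementary facts about probability densities $f$ and $f'$ will be used:
$$\|\sqrt f-\sqrt{f'}\|_2^2\le\|f-f'\|_1,\qquad\text{and}\qquad f'\ge e^{-t}f\ \Longrightarrow\ \|f-f'\|_1\le2t. \tag{4.1}$$
The second holds because $\|f-f'\|_1=2\int(f-f')_+\le2(1-e^{-t})$.

**Lemma 4.1.** *Let $0<\delta\le1$, and let $p\colon K\to[0,1]$ be continuous with $p(u)\ge1/e$ whenever $\|u-1\|\le\delta$. If $u$ is drawn from the density proportional to $p$, then*
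$$\mathbb E[-\log p(u)]\le1+2d^2\log(3/\delta).$$

*Proof.* The group $K$ lies in the unit ball of a real normed space of dimension $2d^2$. By comparing volumes, a maximal subset of $K$ with mutual distances greater than $\delta$ has at most $(3/\delta)^{2d^2}$ points. The $\delta$-balls in $K$ around these points cover $K$ and have equal measure. Hence $I=\int p\ge e^{-1}(\delta/3)^{2d^2}$. Jensen's inequality gives $\int(p/I)\log(p/I)\ge0$, which says that $\mathbb E[-\log p]\le-\log I$. ∎

Fix $0<\theta<1$. For nonempty $T\subseteq[N]$, put
$$\delta_T=\theta^{\,N+1-|T|},$$
and let $\rho_T$ be the density on $K$ proportional to $\exp(-\|u-1\|/\delta_T)$. Multiplying the argument of $\rho_T$ by $a\in K$, on either side, changes $\log\rho_T$ by at most $\|a-1\|/\delta_T$. By (4.1),
$$\|\rho_T(a^{-1}\,\cdot\,)-\rho_T\|_1\le2\|a-1\|/\delta_T. \tag{4.2}$$
By Lemma 4.1, a sample $z$ from $\rho_T$ satisfies
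$$\mathbb E\|z-1\|\le L\delta_T,\qquad\text{where } L=1+2d^2N\log(3/\theta). \tag{4.3}$$
Put $\beta=\theta L$. From $\log x\le(2/e)\sqrt x$ and $d\ge2$ it follows that
$$\beta\le3d^2N\sqrt\theta. \tag{4.4}$$

### 4.2 Registers

Let $\Lambda$ be the set of triples $(v,w,T)$ with $v\sim w$ and $v\in T\subseteq[N]$, and let $M=|\Lambda|\le N^22^N$. Each triple labels a *register* $L^2(K)$ that belongs to the share $\{v,w\}$. It will contain a noisy copy of $h_{v,T}$.

**Construction 4.2.** *Let $g\in\mathbf K$ be Haar distributed, let each $z_{v,w,T}$ have density $\rho_T$, and let all these be independent. Define $y\in K^\Lambda$ by $y_{v,w,T}=h_{v,T}(g)z_{v,w,T}$. Its density is*
$$f(y)=\int_{\mathbf K}\ \prod_{(v,w,T)\in\Lambda}\rho_T\bigl(h_{v,T}(g)^{-1}y_{v,w,T}\bigr)\,dg .$$
*With $w_l$ and $T_l$ as in Construction 3.2, put*
$$\pi(y)=y_{1,1,[1]}\cdots y_{N,N,[N]},\qquad k_{v,T}(y)=y_{w_1,v,T_1}\cdots y_{w_r,v,T_r}.$$
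*For $\gamma\in K_v$, let $\tau\colon K^\Lambda\to K^\Lambda$ replace each coordinate $y_{v,w,T}$ with first index $v$ by*
$$k_{v,T}(y)^{-1}\,\gamma\,k_{v,T}(y)\,y_{v,w,T},$$
*and leave the other coordinates unchanged. Then*
$$(J\psi)(y)=\sqrt{f(y)}\;\pi(y)^{-1}\psi$$
*defines an isometry $J\colon S\to L^2(K^\Lambda)\otimes S$, and $\tilde\gamma F=F\circ\tau^{-1}$ defines a unitary that acts only on registers in shares held by $v$.*

*Proof.* The map $J$ is an isometry because $f$ is a probability density and $\pi(y)$ is unitary.

The factors of $k_{v,T}$ have first index different from $v$, so $\tau$ does not change them. For fixed values of the unchanged coordinates, $\tau$ is a left translation of the others. It is therefore a measure-preserving bijection. Every coordinate that it reads or changes has $v$ as its first or second index. ∎

The tensor factor $S$ in the range of $J$ belongs to no share, and no $\tilde\gamma$ touches it.

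**Lemma 4.3.** *For every party $v$ and every $\gamma\in K_v$,*
$$\|\tilde\gamma J-J\gamma\|\le9MNd\,\theta^{1/4}.$$

*Proof.* The first step is to express $\tau y$ as a noisy copy of the variables of $\gamma\cdot g$. For $T\ni v$, put
$$u_T=h_{v,T}(\gamma\cdot g)^{-1}\,k_{v,T}(y)^{-1}\gamma\,k_{v,T}(y)\,h_{v,T}(g).$$
Let $z'$ be obtained from $z$ by replacing each $z_{v,w,T}$ with $u_Tz_{v,w,T}$. By claim 2 of Construction 3.2,
$$\tau y=\Phi(g,z'),\qquad\text{where }\Phi(g,z)_{x,w,T}=h_{x,T}(\gamma\cdot g)\,z_{x,w,T}.$$
By claim 3 of the same construction,
$$\|u_T-1\|\le2\|k_{v,T}(y)-k^0_{v,T}(g)\|\le2\sum_{l=1}^r\|z_{w_l,v,T_l}-1\|.$$
Here nilpotence enters. Since $|T_l|<|T|$, one has $\delta_{T_l}\le\theta\delta_T$, and (4.3) yields
$$\mathbb E\|u_T-1\|\le2N\beta\,\delta_T. \tag{4.5}$$

Next consider how much $\tau$ changes $f$. The $u_T$ are functions of $g$ and of the noise variables with first index different from $v$. Conditionally on these, the $z'_{v,w,T}$ are independent with densities $\rho_T(u_T^{-1}\,\cdot\,)$. The $L^1$ distance between two product densities is at most the sum of the distances between their factors. By (4.2) and (4.5), the laws of $(g,z')$ and $(g,z)$ are thus at $L^1$ distance at most
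$$\sum_{w\sim v}\ \sum_{T\ni v}2\,\mathbb E\|u_T-1\|/\delta_T\le4MN\beta.$$
Applying $\Phi$ cannot increase this distance. Now $\Phi(g,z')=\tau y$ has density $f\circ\tau^{-1}$, while $\Phi(g,z)$ has density $f$ by claim 1 of Construction 3.2. Since $\tau$ preserves measure,
$$\|f-f\circ\tau\|_1\le4MN\beta. \tag{4.6}$$

Then consider $\pi$. By claim 4 of Construction 3.2 and (4.3), $\mathbb E\|\pi(y)-g_{[N]}\|\le N\beta$. The same argument applies to $\tau y=\Phi(g,z')$, where only one of the $N$ noise factors has changed, namely by $u_{[v]}$. With (4.5) this gives $\mathbb E\|\pi(\tau y)-\gamma g_{[N]}\|\le3N\beta$. Two unitaries are at distance at most $2$, so
$$\mathbb E\|\pi(\tau y)-\gamma\pi(y)\|^2\le8N\beta. \tag{4.7}$$

Finally let $\psi\in S$ be a unit vector. The value of $\tilde\gamma J\psi-J\gamma\psi$ at the point $\tau y$ is
$$\sqrt{f(y)}\,\bigl(\pi(y)^{-1}-\pi(\tau y)^{-1}\gamma\bigr)\psi+\bigl(\sqrt{f(y)}-\sqrt{f(\tau y)}\bigr)\pi(\tau y)^{-1}\gamma\psi .$$
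The operator in the first term has norm $\|\pi(\tau y)-\gamma\pi(y)\|$. By (4.7), (4.6) and (4.1), the $L^2$ norm of the whole expression is at most
$$\sqrt{8N\beta}+\sqrt{4MN\beta}\le5\sqrt{MN\beta}.$$
The claim follows from (4.4). ∎

### 4.3 Truncation

It remains to make the registers finite-dimensional. For an integer $D\ge1$ and $\lambda\in\Lambda$, let $P_\lambda$ project register $\lambda$ orthogonally onto the polynomials of degree at most $D$ in the real and imaginary parts of the matrix entries. This subspace has dimension at most $(D+1)^{2d^2}$. Put $P=\prod_\lambda P_\lambda$.

**Lemma 4.4.** $\|(1-P)J\|\le6Md\,\theta^{-N/2}D^{-1/8}$.

*Proof.* Fix $\lambda\in\Lambda$ and a unit vector $\psi$, and let $F=J\psi$. For $u\in K$, let $F^u$ be $F$ with the argument $y_\lambda$ replaced by $y_\lambda u$. Put $t=\theta^{-N}\|u-1\|$. The replacement changes $\log f$ by at most $t$, and it changes $\pi$ by at most $\|u-1\|\le\sqrt{2t}$. By (4.1),
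$$\|F^u-F\|\le2\sqrt{2t}\le3\theta^{-N/2}\|u-1\|^{1/2}. \tag{4.8}$$

Let $\kappa$ be the density on $K$ proportional to
$$p(u)=\Bigl(\tfrac12+\tfrac1{2d}\operatorname{Re}\operatorname{tr}u\Bigr)^D=\Bigl(1-\tfrac1{4d}\|u-1\|_{\mathrm F}^2\Bigr)^D,$$
where $\|\cdot\|_{\mathrm F}$ is the Frobenius norm. If $\|u-1\|\le D^{-1/2}$, then $p(u)\ge(1-\frac1{4D})^D\ge\frac34$. Moreover $-\log p(u)\ge\frac D{4d}\|u-1\|^2$ for all $u$. Lemma 4.1 therefore gives
$$\mathbb E_\kappa\|u-1\|^2\le\frac{4d}D\bigl(1+2d^2\log(3\sqrt D)\bigr)\le12d^3D^{-1/2}. \tag{4.9}$$

The average $\bar F=\int\kappa(u)F^u\,du$ can be written as
$$\bar F(y)=\int_K\kappa(y_\lambda^\dagger x)\,F(\dots,x,\dots)\,dx,$$
which is a polynomial of degree at most $D$ in $y_\lambda$. Hence $\bar F$ lies in the range of $P_\lambda$. By (4.8), (4.9) and Jensen's inequality,
$$\|F-P_\lambda F\|\le\|F-\bar F\|\le3\theta^{-N/2}\bigl(12d^3D^{-1/2}\bigr)^{1/4}\le6d\,\theta^{-N/2}D^{-1/8}.$$
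The $P_\lambda$ are commuting projections, so summing over $\lambda$ completes the proof. ∎

**Theorem 4.5 (Sharing).** *For every commutation system and every $0<\varepsilon<1$, there are finite-dimensional spaces $H_e$, one for each share $e$, and an isometry*
$$J'\colon S\longrightarrow\Bigl(\bigotimes_eH_e\Bigr)\otimes S$$
*with the following properties.*

1. *For every party $v$ and every $\gamma\in K_v$ there is a unitary $\gamma'$, acting only on the shares held by $v$, such that $\|\gamma'J'-J'\gamma\|\le\varepsilon$.*
2. *$\sum_e\log_2\dim H_e\le c^Nd^2\log(d/\varepsilon)$.*

*If $K$ is finite, one can instead have $\gamma'J'=J'\gamma$ exactly, with $\sum_e\log_2\dim H_e\le N^22^N\log_2|K|$.*

*Proof.* Put
$$\eta=\frac{\varepsilon^2}{36},\qquad\theta=\Bigl(\frac\eta{9MNd}\Bigr)^4,\qquad D=\bigl\lceil(6Md\,\theta^{-N/2}/\eta)^8\bigr\rceil .$$
The bounds in Lemmas 4.3 and 4.4 are then both at most $\eta$. Let $H_e$ be the tensor product of the truncated registers in share $e$. The total number of qubits is at most $2Md^2\log_2(D+1)$, and $\log(D+1)=O\bigl(N\log(MNd/\varepsilon)\bigr)$. This proves claim 2.

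The singular values of $PJ$ lie in $[1-\eta,1]$. Its polar part $J'$ is therefore an isometry into the range of $P$, with $\|J'-PJ\|\le\eta$. Let $Q$ be the restriction of $P\tilde\gamma$ to the range of $P$. Since $P$ is a product over the registers, $Q$ is a contraction acting only on the shares held by $v$. One has $\|QPJ-PJ\gamma\|\le2\eta$, and hence
$$\|QJ'-J'\gamma\|\le4\eta.$$
Write $Q=\gamma'|Q|$, where $\gamma'$ is a unitary on the same shares. Any unit vector $\chi$ in the range of $J'$ has $\|Q\chi\|\ge1-4\eta$. Since $(1-x)^2\le1-x^2$ on $[0,1]$,
$$\|\gamma'\chi-Q\chi\|^2=\|(1-|Q|)\chi\|^2\le1-\|Q\chi\|^2\le8\eta.$$
Thus $\|\gamma'J'-J'\gamma\|\le4\eta+\sqrt{8\eta}\le\varepsilon$, which is claim 1.

If $K$ is finite, the registers are finite-dimensional from the start. Carry out Construction 4.2 with all $z_\lambda=1$, taking for $f$ the density of the resulting $y$. By Construction 3.2, $f\circ\tau=f$, and $\pi(\tau y)=\gamma\pi(y)$ on the support of $f$. Hence $\tilde\gamma J=J\gamma$. ∎

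## 5 Realisation

### 5.1 Rewriting

On a space with basis $|0\rangle,\dots,|r-1\rangle$, the *Weyl operators* are
$$X|x\rangle=|x+1\bmod r\rangle,\qquad Z|x\rangle=\omega^x|x\rangle,\qquad\text{where }\omega=e^{2\pi i/r}.$$
Fix a basis in every $A_j$ and $B_i$. The **Weyl group** of a dilation is the group generated by the Weyl operators on the $A_j$ together with the operators $U^\dagger XU$ and $U^\dagger ZU$ for the Weyl operators on the $B_i$.

**Theorem 5.1.** *Let the channel $\mathcal E$ have a dilation of type $q$ and dimension $d\ge2$. For every $0<\varepsilon<1$ there is a one-round network $G$ of type $q$ such that*
$$\|\operatorname{eval}(G)-\mathcal E\|_\diamond\le\varepsilon,$$
*and the size of $G$ is at most $c^{\,m+n}d^2\log(d/\varepsilon)$. If the Weyl group of the dilation is finite, there is a one-round network of type $q$ whose value is exactly $\mathcal E$.*

*Remark.* The proof starts from a network that has the right value but far too many paths, because all its gates act on one common edge. The sharing theorem supplies a rewrite rule that splits this edge.

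*Proof.* Form a commutation system on $S=A_0\otimes A$ whose $N=m+n$ parties are the inputs and outputs. Input $j$ and output $i$ are adjacent when $q_{ij}=1$, and there are no other adjacencies. The group of input $j$ is generated by the Weyl operators on $A_j$. The group of output $i$ is generated by the Weyl operators on $B_i$, conjugated by $U^\dagger$. The groups of two different inputs commute, as do those of two different outputs. The remaining commutations hold because the dilation has type $q$. Apply Theorem 4.5 with error $\eta=\varepsilon/(4N)$.

*The initial network.* Let $|\hat k\rangle=r^{-1/2}\sum_x\omega^{kx}|x\rangle$. On two copies of $\mathbb C^r$, put
$$\Theta=\Bigl(\sum_k|\hat k\rangle\langle\hat k|\otimes Z^k\Bigr)\Bigl(\sum_x|x\rangle\langle x|\otimes X^x\Bigr).$$
The right factor takes $|x\rangle|0\rangle$ to $|x\rangle|x\rangle$. Since $\langle\hat k|x\rangle=r^{-1/2}\omega^{-kx}$, the left factor takes this to $|0\rangle|x\rangle$. Thus $\Theta$ moves a state from the first copy to the second, and $\Theta^{-1}$ moves it back.

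Take a copy of $S$, called the *bus*, in the state $\alpha\otimes|0\rangle$. For each $j$, use $\Theta$ to move the contents of input leg $j$ into the factor $A_j$ of the bus. Next identify the bus with $B_0\otimes B$ by means of $U$. For each $i$, use $\Theta^{-1}$ to move the factor $B_i$ of the bus onto output leg $i$, which starts in the state $|0\rangle$. Finally apply $J'$ to the bus and discard everything except the output legs. The value of this network is exactly $\mathcal E$.

*The rule.* Apart from $J'$, the network has $2N$ gates. Each has the form
$$C=\sum_k\Pi_k\otimes\gamma_k,$$
where the $\Pi_k$ are orthogonal projections on the leg of one party $v$, summing to the identity, and $\gamma_k\in K_v$. Let $C'=\sum_k\Pi_k\otimes\gamma_k'$. This is a unitary acting only on the leg of $v$ and the shares held by $v$. Consider the rewrite rule
$$(1\otimes J')\,C\ \longmapsto\ C'\,(1\otimes J').$$
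The difference between its two sides is block diagonal with blocks $J'\gamma_k-\gamma_k'J'$, so it has norm at most $\eta$.

Apply the rule $2N$ times, moving $J'$ from the end of the bus to its beginning. Before the discarding, every context in which the rule is applied consists of isometries. The total isometry therefore changes by at most $2N\eta$ in norm, and the channel changes by at most $4N\eta=\varepsilon$ in diamond norm.

*The final network.* The rewritten network groups into vertices as follows.

- The source prepares $J'(\alpha\otimes|0\rangle)$ and discards the factor $S$. It sends each singleton share to its party, and each share of an adjacent pair to the input of that pair.
- Encoder $j$ applies its two gates $C'$. It sends the share that it has in common with output $i$ to decoder $i$, and discards the rest.
- Decoder $i$ prepares its leg in the state $|0\rangle$, applies its two gates $C'$, and discards its shares.

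Two inputs hold no common share, and neither do two outputs. This is therefore a one-round network of type $q$. Each share passes along at most two edges, so the size bound follows from Theorem 4.5. If the Weyl group is finite, the last part of that theorem makes every rewriting step exact. ∎

**Corollary 5.2.** *For a channel $\mathcal E$ and a Boolean matrix $q$, the following are equivalent:*

(a) *$\mathcal E$ is a limit of values of one-round networks of type $q$.*

(b) *$\mathcal E$ is a limit of values of networks with transference at most $q$.*

(c) *$\mathcal E$ is a limit of channels that have a dilation of type $q$.*

*If $\mathcal E$ is unitary, these are also equivalent to:*

(d) *$\mathcal E$ does not signal from $j$ to $i$ whenever $q_{ij}=0$.*

*Proof.* Clearly (a) implies (b). Lemma 2.4 shows that (b) implies (c). Theorem 5.1 shows that (c) implies (a), since a dilation can always be enlarged to have $d\ge2$. Absence of signalling is a closed condition, so (c) implies (d). A unitary channel satisfying (d) is its own dilation of type $q$. ∎

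### 5.2 Spacetimes

Only the causal order of a spacetime matters here, so let it be any partially ordered set. Place input $j$ at a point $a_j$ and output $i$ at a point $b_i$. Assume that some point $o$ precedes all of these, as is always the case in Minkowski space. Put $q_{ij}=1$ if and only if $a_j\preceq b_i$.

A channel is **realisable** if it is the value of a network whose vertices can be placed at points so that the tail of every edge precedes or equals its head. Here input leg $j$ starts at $a_j$ and output leg $i$ ends at $b_i$. A channel is **free of superluminal influence** if it has a dilation of type $q$.

**Corollary 5.3.** *Every realisable channel is free of superluminal influence. Conversely, every channel that is free of superluminal influence is a limit of realisable channels. A unitary channel is a limit of realisable channels if and only if it does not signal superluminally.*

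*Proof.* A network placed in the spacetime has transference at most $q$, by transitivity of the order. A one-round network of type $q$ can be placed with its source at $o$, its encoders at the $a_j$, and its decoders at the $b_i$. Now apply Lemma 2.4, Theorem 5.1 and Corollary 5.2. ∎

**Example 5.4.** The Weyl group of a Clifford unitary on qubits consists of Pauli operators, with phases that are powers of $i$. The Weyl group of a permutation of the computational basis consists of monomial matrices whose nonzero entries are roots of unity of bounded order. Both groups are finite. These unitaries are therefore exactly realisable in every spacetime arrangement in which they do not signal superluminally.

**Example 5.5.** When $q$ is the $2\times2$ matrix of ones, a one-round network is a protocol for non-local quantum computation. Theorem 5.1 implements every bipartite unitary of total dimension $d$ with $O(d^2\log(d/\varepsilon))$ qubits of entanglement and communication. The protocol of Beigi and König [3], based on port-based teleportation, has cost polynomial in $1/\varepsilon$. Logarithmic dependence was obtained for two-qubit gates by Gonzales and Chitambar [8].

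The passage to limits in Corollary 5.3 cannot be avoided. In the arrangement of Example 5.5, Folkertsma, Grinko, Muuss and Speelman [7] have shown that the unitaries with an exact finite-dimensional protocol form only countably many orbits under local unitaries. Almost every two-qubit gate thus has none.

Nor can the dilation be allowed to have infinite dimension. By [10] there is a bipartite correlation, produced by commuting measurements on an infinite-dimensional space, that is not a limit of finite-dimensional tensor product correlations. Performing those measurements coherently, controlled by the two inputs, gives a unitary dilation whose type is the $2\times2$ identity matrix. One-round networks of that type produce only tensor product correlations.

Some questions lie outside these results. The networks constructed here use an entangled source and discard systems, so they do not address the hypothesis of Lorenz and Barrett [12], which asks for exact decompositions into unitary gates with direct sums. It is also left open whether infinite-dimensional edges always permit an exact realisation, and whether the factor $c^{\,m+n}$ can be made polynomial.
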